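\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\mO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfU}{\mathbf U}
\newcommand{\bfS}{\mathbf S}
\newcommand{\bfM}{\mathbf M}
\newcommand{\bfH}{\mathbf H}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}

\title{Ramanujan congruence subgroups of unitary groups:\\ Towers in dimension four and finiteness beyond}
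\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Definite Hermitian forms in two and three variables give rise to infinite families of Ramanujan graphs and complexes. Dalal, Evra and Parzanchevski expected that no such families exist in four or more variables. We show that the threshold is five.

First, we construct explicit infinite towers of Ramanujan congruence subgroups for the form $\diag(1,1,1,2)$ over the Eisenstein integers. They are defined by preserving an alternating form modulo $N$ up to a scalar. Their nontrivial spherical spectrum is tempered at every prime not dividing $N$, and at $2$ and $3$ so is their Iwahori-spherical spectrum. The same argument gives optimal Hecke operators on $\R\mathbb P^5$.

Second, we prove that the $\p$-arithmetic unitary group of any definite Hermitian form in at least five variables, over any CM field, has only finitely many Ramanujan congruence subgroups.
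\end{abstract}

\tableofcontents

\section{Introduction}

By a \emph{matrix unitary group} $\bfU_n$ we mean the unitary group of a totally definite $n\times n$ Hermitian matrix over a CM field. This paper has two goals:
\begin{enumerate}
\item Construct infinite towers of Ramanujan congruence subgroups in a matrix $\bfU_4$.
\item Prove that a matrix $\bfU_n$ with $n\ge5$ has only finitely many of them.
\end{enumerate}
In \cite[\S1]{DEP}, Dalal, Evra and Parzanchevski state the expectation that infinite Ramanujan families do not exist for $n\geq4$. This is their reason for turning to the Sarnak--Xue Density Hypothesis. We find that the expectation is correct for $n\ge5$ and fails for $n=4$, in one of the class number one groups constructed in \cite{DEP}.

Two notions of Ramanujan quotient are in use, and both goals are met for each.

\begin{defn}
Let $G$ be a $p$-adic unitary group modulo its center, $\Gamma\le G$ a cocompact lattice, and $J\le G$ a compact open subgroup. We call $\Gamma$ \emph{$J$-Ramanujan} if every irreducible subrepresentation of $L^2(\Gamma\backslash G)$ with a nonzero $J$-fixed vector is one-dimensional or tempered. We say \emph{Ramanujan} if $J$ is an Iwahori subgroup, as in \cite{LLP,DEP}. We say \emph{vertex-Ramanujan} if $J$ is the stabilizer of the base vertex of the building, as in \cite{LSV}.
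\end{defn}

\begin{thm}\label{thm:I-main}
Let $\mO=\Z[\frac{1+\sqrt{-3}}2]$ and $H=\diag(1,1,1,2)$. Let $N$ be a positive integer all of whose prime factors are $1$ modulo $3$, and fix a ring homomorphism $\mO\to\Z/N$. For a prime $p\nmid N$, let $\Lambda_p(N)$ be the group
\[
\left\{g\in GL_4(\mO[1/p])\;\middle|\; g^*Hg=H,\ \ (g\bmod N)\in GSp_4(\Z/N)\right\}
\]
modulo scalars. Then $[\Lambda_p(1):\Lambda_p(N)]\to\infty$ with $N$, and:
\begin{enumerate}
\item $\Lambda_p(N)$ is vertex-Ramanujan for all $N$ and all $p\nmid N$. If $p\equiv1\pmod 3$, it is a lattice in $PGL_4(\Q_p)$.
\item $\Lambda_2(N)$ and $\Lambda_3(N)$ are Ramanujan for all $N$.
\item If $p\equiv1\pmod3$, the Hecke operator $T_p$ of degree $p^3+p^2+p+1$ has norm at most $4p^{3/2}$ on functions of mean zero on $PU(4)/PSp(2)=\R\mathbb P^5$ (see Section \ref{sec:H} for its definition).
\end{enumerate}
\end{thm}

\begin{thm*}[\ref{thm:F-finite}, simplified version]
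Let $n\geq5$. For any matrix $\bfU_n$ and any prime $\p$, the principal $\p$-arithmetic group modulo scalars has only finitely many vertex-Ramanujan congruence subgroups, and hence only finitely many Ramanujan ones.
\end{thm*}

Infinite families for $n=2$ are due to Lubotzky, Phillips and Sarnak \cite{LPS88}, who also found optimal Hecke operators on $S^2$ \cite{LPS86}. For $n\geq3$ there are non-tempered automorphic forms. Nevertheless, Evra and Parzanchevski \cite{EP}, and later Evra, Feigon, Maurischat and Parzanchevski \cite{EFMP}, found levels in $\bfU_3$ which no non-tempered Arthur packet can have. We follow their strategy. In higher dimension, earlier constructions use division algebras: see \cite{LSV} in positive characteristic, and \cite{Clo,DMZ} in characteristic zero.

In $\bfU_4$ there are two large families of non-tempered parameters, $\tau\boxtimes S_2$ and $(\chi\boxtimes S_2)\oplus\tau$, where $\tau$ is a form on $GL_2$. The first is excluded by a local obstruction at the inert prime $2$, where our group is not quasisplit. The second is controlled by the symplectic level. This forces $\tau\otimes\chi$ to be unramified at $N$, which reduces the problem to $N=1$. Behind this is the fact that $Sp_4$ is transitive on the Hermitian sphere $SL_4/SL_3$. Conversely, we show that the level of a Ramanujan congruence subgroup must be nearly transitive on such spheres, and for $n\ge6$ on pairs of vectors as well. This is a quantitative form of the principle of Burger and Sarnak \cite{BS}, and for $n\ge5$ it leaves finitely many levels.

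Let us state the limits of these results. For $p\geq5$, Theorem \ref{thm:I-main} concerns only the spherical spectrum, and for $p=2,3$ the buildings are trees. The groups $\Lambda_p(N)$ have torsion, so their quotients are weighted complexes. The finiteness theorem is for a fixed group, and gives no effective bound. Theorem \ref{thm:I-main} uses the endoscopic classification \cite{Mok,CZ}, whose previously missing ingredients are provided by the preprints \cite{AGI,HD}. The finiteness theorem does not use it.

\paragraph{Organization of the paper.}
Section \ref{sec:U} introduces the group and its level subgroups. Section \ref{sec:A} recalls the endoscopic classification and derives the local constraints that we need. Section \ref{sec:R} proves temperedness, and Section \ref{sec:H} deduces Theorem \ref{thm:I-main}. Section \ref{sec:F}, which can be read independently, proves finiteness for $n\geq5$.

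\section{Unitary groups}\label{sec:U}

In this section we fix the notation used until the end of Section \ref{sec:H}.

Let $E=\Q(\sqrt{-3})$, let $\omega_E$ be its quadratic character, and let $V$ be $E^4$ with the form $H=\diag(1,1,1,2)$. Let $\bfG$ be the unitary group scheme of $H$ over $\Z$. Write $G_v=\bfG(\Q_v)$, $K_v=\bfG(\Z_v)$, $K=\prod_{v<\infty}K_v$ and $C=\bfG(\Z)$.

\begin{prop}[{\cite[\S3, \S4]{DEP}}]\label{prop:U-class}
We have $\bfG(\A)=\bfG(\Q)G_\infty K$. For $v=2,3$ the space $V_v$ has Witt index one, and $K_v$ is a special maximal compact subgroup. The building of $G_2$ is a $9$-regular tree. The building of $G_3$ is a $(10,4)$-biregular tree, in which $K_3$ fixes a vertex of degree $10$. Both groups preserve the types of vertices.
\end{prop}

Let $\bfU_1$ be the norm one torus of $E$. Its characters $\xi$, local or automorphic, correspond to characters $\xi_E(z)=\xi(z/\bar z)$ that are trivial on $\Q_v^\times$, respectively on $\A^\times$. Let $\kappa\colon\bfU_1(\Q_3)\to\{\pm1\}$ be reduction modulo $\sqrt{-3}$. Then $\kappa_E$ is the unramified quadratic character of $E_3^\times$.

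Put $K_3'=K_3\cap\ker(\kappa\circ\det)$ and $K_2'=K_2$. These are the parahoric subgroups of the base vertices.

For a split prime $q$, a choice of place $w\mid q$ identifies $G_q$ with $GL_4(\Q_q)$ and $K_q$ with $GL_4(\Z_q)$. For $q\mid N$ we use the place determined by $\mO\to\Z/N$.

\begin{defn}
Let $K(N)$ be the preimage of $GSp_4(\Z/N)$ in $K$. Let $K'(N)$ be the subgroup of $K(N)$ whose component at $3$ is $K_3'$.
\end{defn}

\section{Arthur parameters}\label{sec:A}

This section recalls the classification of automorphic representations of $\bfG$, and relates the level of a representation to its parameter.

A \emph{parameter} is a formal sum $\psi=\bigoplus_i\tau_i\boxtimes S_{d_i}$ of distinct terms. Here $S_d$ is the $d$-dimensional irreducible representation of $SL_2(\mathbb C)$, each $\tau_i$ is a unitary cuspidal representation of $GL_{n_i}(\A_E)$, and $\sum n_id_i=4$. Moreover, $\tau_i$ is conjugate-symplectic if $d_i$ is odd and conjugate-orthogonal if $d_i$ is even. For a character, this means that its restriction to $\A^\times$ is $\omega_E$, respectively trivial. The local components of $\tau_i$ have the same parity as $\tau_i$ \cite{Mok}.

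The parameter is \emph{generic} if all $d_i=1$. Its component group $\mathcal S_\psi$ is the $\Z/2$-vector space with basis the summands of $\psi$. It maps to the local component groups $\mathcal S_{\psi_v}$ and carries Arthur's character $\epsilon_\psi$. For $\psi=(1\boxtimes S_2)\oplus\tau$ with $\tau$ cuspidal, $\epsilon_\psi$ takes the value $\varepsilon(\frac12,\tau)$ on both basis elements. We write $\phi_{\psi_v}$ for the Langlands parameter obtained from $\psi_v$ by replacing $S_d$ with $|\cdot|^{(d-1)/2}\oplus\dots\oplus|\cdot|^{(1-d)/2}$.

Since $\bfG$ is anisotropic, the multiplicity formula of Chen and Zou applies to all parameters, generic or not.

\begin{thm}[{\cite[Theorems 2.1 and 2.5, \S5, \S7]{CZ}}]\label{thm:A-AMF}
Every automorphic representation $\pi$ of $\bfG$ has a unique parameter $\psi$ such that $\pi_v$ has Langlands parameter $\phi_{\psi_v}$ for almost all $v$. There are finite multisets $\Pi_{\psi_v}$ of representations of $G_v$, whose members carry characters $\langle\cdot,\pi_v\rangle$ of $\mathcal S_{\psi_v}$. They depend only on $\psi_v$ and on auxiliary choices made once and for all, and satisfy:
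\begin{enumerate}
\item The automorphic representations with parameter $\psi$ are the restricted products $\bigotimes\pi_v$ with $\pi_v\in\Pi_{\psi_v}$ and $\prod_v\langle\cdot,\pi_v\rangle=\epsilon_\psi$ on $\mathcal S_\psi$.
\item If $v$ is split, then $\mathcal S_{\psi_v}$ is trivial and $\Pi_{\psi_v}$ consists of the representation of $GL_4(\Q_v)$ with Langlands parameter $\phi_{\psi_w}$.
\item The members of $\Pi_{\psi_\infty}$ have the infinitesimal character of $\phi_{\psi_\infty}$.
\item If $\psi$ is generic, then $\Pi_{\psi_v}$ is the $L$-packet of $\phi_{\psi_v}$.
\end{enumerate}
\end{thm}

As $G_\infty$ is compact, part (3) shows that each $\tau_i$ in the parameter of $\pi$ is regular algebraic up to a unitary conjugate self-dual twist. By the Ramanujan conjecture for such representations, in the form completed by Caraiani \cite{Car},
\begin{equation}\label{eq:temp}
\text{each $\tau_i$ is tempered at every finite place.}
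\end{equation}

The next proposition contains the obstruction at $2$. Its proof uses Howe's notion of rank \cite{How}.

\begin{prop}\label{prop:A-theta}
Let $\pi$ be an automorphic representation of $\bfG$ with parameter $\psi$.
\begin{enumerate}
\item If $q\ge5$ and $\pi_q^{K_q}\neq0$, then $\psi_q$ is unramified.
\item $\psi_2\neq(1\boxtimes S_2)\oplus(1\boxtimes S_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the theta lift of $\pi$ to the quasisplit group $\bfU(5,5)$, with trivial splitting characters. It is square-integrable because $5>\dim V$ (Weil's convergence criterion, see \cite{Li}).

Let $T=\diag(H,0)$. The elements of $V^5$ with Gram matrix $T$ form one free $\bfG(\Q)$-orbit, that of $x_0=(e_1,\dots,e_4,0)$. Hence the lift of $f\in\pi$ by a Schwartz function $\Phi$ has $T$-th Fourier coefficient
\[
\int_{\bfG(\A)}\Phi(g^{-1}x_0)\overline{f(g)}\,dg
\]
at the identity. The orbit is closed, so this is nonzero for a suitable $\Phi$. In the situation of (1) we may take $f$ to be $K_q$-fixed and $\Phi_q$ to be the indicator function of the standard lattice.

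Thus some irreducible summand $\Theta$ of the lift has a nonzero $T$-th coefficient, and in case (1) it is unramified at $q$. By the unramified theta correspondence, the parameter of $\Theta$ is $\Psi=\psi\oplus(1\boxtimes S_6)$. By \cite[Theorem 2.5.2]{Mok}, each $\Theta_v$ lies in Mok's packet for $\Psi_v$.

(1) We argue as in \cite[Lemma 4.1.1]{Tai}. Unramified members of a packet carry the trivial character \cite[Theorem 2.5.1]{Mok}. So the stable character of $\Psi_q$ is positive on the unit of the spherical Hecke algebra. By the fundamental lemma, the representation of $GL_{10}(E_q)$ attached to $\Psi_q$ has a spherical vector, and so $\Psi_q$ is unramified.

(2) Suppose equality holds. Then $\Psi_2$ factors through the Levi subgroup $GL_2(E_2)\times U(3,3)$, on which its packet is the trivial representation. So $\Theta_2$ is a constituent of $I=\Ind_P^{U(5,5)}1$, where $P$ is the stabilizer of an isotropic plane.

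Write the split ten-dimensional space as a sum $Y\oplus Y'$ of isotropic subspaces, and let $R$ be the unipotent radical of the stabilizer of $Y$. Then $R$ is the group of Hermitian tensors in $Y\otimes\bar Y$. We view $T$ as a Hermitian form on $Y$, which defines a character $e_T$ of $R$. The Fourier coefficient gives an $(R,e_T)$-equivariant functional on $\Theta_2$. By exactness of the twisted Jacquet functor there is one on $I$. By localization \cite[\S6]{BZ}, there is an isotropic plane $X$ such that $e_T$ is trivial on the stabilizer of $X$ in $R$.

This stabilizer contains all Hermitian tensors on $Y\cap X^\perp$. Hence $T$ vanishes on $Y\cap X^\perp$, which has dimension at least $3$. The radical of $T$ is a line, so $V_2$ contains a totally isotropic plane. This contradicts Proposition \ref{prop:U-class}.
\end{proof}

By the \emph{semisimplification} of a Langlands parameter we mean the underlying representation of the Weil group. For the Steinberg representation $\mathrm{St}$ of $GL_2$ it is $|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$.

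\begin{lem}\label{lem:A-support}
Let $\pi$ be automorphic with parameter $\psi$, let $v\in\{2,3\}$, and assume $\pi_v^{K'_v}\ne0$. Then the semisimplification of $\phi_{\psi_v}$ is
\[
\eta\otimes\left(\alpha\oplus\alpha^{-1}\oplus|\cdot|^{1/2}\oplus|\cdot|^{-1/2}\right),
\]
where $\alpha$ is unramified, $\eta=1$ if $v=2$, and $\eta\in\{1,\kappa_E\}$ if $v=3$.
\end{lem}

\begin{proof}
We use the $\gamma$-factors of Lapid and Rallis \cite{LR}. They are multiplicative under parabolic induction and satisfy the global functional equation.

Put $R_u(s)=\gamma(s,\pi_u)/\gamma(s,\phi_{\psi_u})$ for each place $u$ of $\Q$. The two functional equations give $\prod_{u\in S}R_u=1$ for a finite set $S\ni v$. For a prime $u$, the function $R_u$ is rational in $u^{-s}$. The divisor of $R_\infty$ lies on finitely many horizontal lines. A zero or pole of $R_v$ would repeat along a progression of step $2\pi i/\log v$, and such a progression meets the divisor of each other $R_u$ in a finite set. Therefore $\gamma(s,\pi_v)$ and $\gamma(s,\phi_{\psi_v})$ have the same divisor. This holds for every automorphic $\pi$.

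In our case $K_v$ acts on some vector by $\xi\circ\det$, where $\xi=1$, or $v=3$ and $\xi=\kappa$. Put $\eta=\xi_E$. The minimal Levi subgroup of $G_v$ is $E_v^\times\times U^{an}$, with $U^{an}$ a compact unitary group in two variables. Since $K_v$ is special, $\pi_v$ is a subquotient of $\Ind(\eta\alpha\otimes\xi\circ\det)$ for some unramified $\alpha$.

The character $\xi\circ\det$ of $G_v$ is the case $\alpha=|\cdot|^{3/2}$. It is a component of a one-dimensional automorphic representation with local parameter $\eta\boxtimes S_4$. Applying the comparison of divisors to this representation, we see that the $\gamma$-factor of $\xi\circ\det$ on $U^{an}$ has the divisor of $\gamma(s,\eta|\cdot|^{1/2}\oplus\eta|\cdot|^{-1/2})$. Applying it to $\pi$, we see that $\gamma(s,\phi_{\psi_v})$ has the same divisor as the $\gamma$-factor of the displayed representation.

Finally, let $D$ be the divisor on $\mathbb C^\times$ formed by the Frobenius eigenvalues of the unramified constituents of the semisimplification. Let $Q$ be the size of the residue field of $E_v$. In the variable $Q^s$, the divisor of the $\gamma$-factor is $D$ minus its translate by $Q$. This determines $D$, and the lemma follows.
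\end{proof}

\section{Ramanujan adelic groups}\label{sec:R}

The goal of this section is the following theorem. The weights in it are those occurring in $L^2(\R\mathbb P^5)$.

\begin{thm}\label{thm:R-tempered}
Let $\pi$ be an automorphic representation of $\bfG$ with a nonzero $K'(N)$-fixed vector. Assume that $\pi_\infty$ has highest weight $(k,k,-k,-k)$ for some $k\ge0$. Then $\pi$ is one-dimensional or tempered at every place.
\end{thm}

We start with the local effect of the symplectic level.

\begin{lem}\label{lem:R-symplectic}
Let $\chi$ be a character of $\Q_q^\times$ and $\tau$ an irreducible representation of $GL_2(\Q_q)$. If the induced representation $(\chi\circ\det)\times\tau$ of $GL_4(\Q_q)$ has a nonzero $GSp_4(\Z_q)$-fixed vector, then $\tau\otimes\chi$ is unramified.
\end{lem}

\begin{proof}
Let $f$ be the fixed vector, and let $U_0$ be the plane stabilized by the inducing parabolic. Planes that are nondegenerate for the alternating form are dense in the Grassmannian. So $f(x)\ne0$ for some $x\in GL_4(\Z_q)$ such that $U=x^{-1}U_0$ is nondegenerate.

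Let $L=\Z_q^4$, $M=L\cap U$ and $M'=L\cap U^\perp$. The dual lattice of $M$ is $c^{-1}M$ for some nonzero $c\in\Z_q$. Since $L$ is self-dual, its projections to $U$ and $U^\perp$ are the duals of $M$ and $M'$. Hence $L/(M\oplus M')$ is the graph of an isomorphism
\[
\iota\colon c^{-1}M/M\longrightarrow c^{-1}M'/M'.
\]
Given $h\in GL(M')$, lift $\iota^{-1}h\iota$ to an element $g\in GL(M)$ with $\det g=\det h$. This is possible because the determinants already agree modulo $c$. Then $g\oplus h$ is a symplectic similitude which preserves $L$ and $U$, and it acts on $L/M\cong c^{-1}M'$ by $h$.

Invariance of $f$ now gives $\chi(\det h)\tau(h)f(x)=f(x)$ for every $h\in GL(L/M)\cong GL_2(\Z_q)$.
\end{proof}

In the next two propositions $\pi$ is as in Theorem \ref{thm:R-tempered}, and $\psi$ is its parameter.

\begin{prop}\label{prop:R-Speh}
The parameter $\psi$ is not of the form $\tau\boxtimes S_2$, where $\tau$ is either cuspidal on $GL_2$ or a sum of two characters.
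\end{prop}

\begin{proof}
Suppose that it is. By \eqref{eq:temp} and Lemma \ref{lem:A-support}, $\tau_2$ is $\beta\,\mathrm{St}$ or $\beta\oplus\beta'$, with $\beta,\beta'$ unitary and unramified.

In the first case the semisimplification of $\phi_{\psi_2}$ has exponents $1,0,0,-1$. It does not contain $|\cdot|^{1/2}$, contrary to the lemma.

In the second case the lemma gives $\beta=1$ and $\beta'^2=1$, after reordering. Since $2$ is inert, the unramified quadratic character of $E_2^\times$ is conjugate-symplectic. As $\tau_2$ is conjugate-orthogonal, we must have $\beta'=1$. This contradicts Proposition \ref{prop:A-theta}(2).
\end{proof}

\begin{prop}\label{prop:R-endo}
The parameter $\psi$ is not of the form $(\chi\boxtimes S_2)\oplus\tau$, with $\tau$ cuspidal on $GL_2$.
\end{prop}

\begin{proof}
Suppose that it is, and put $\tau_0=\tau\otimes\chi$. This is again conjugate-symplectic. It has the following properties.
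\begin{enumerate}
\item[(a)] \emph{It is unramified away from $6$.} At $q\nmid6N$, both $\chi$ and $\tau$ are unramified by Proposition \ref{prop:A-theta}(1). At $q\mid N$ we have $\pi_q=(\chi_w\circ\det)\times\tau_w$ by Theorem \ref{thm:A-AMF}(2), since unitary induction is irreducible for $GL_4$. So $\tau_{0,w}$ is unramified by Lemma \ref{lem:R-symplectic}, and so is its dual $\tau_{0,\bar w}$.
\item[(b)] \emph{At $2$ and $3$ its semisimplification is unramified, and so is $\chi$.} This follows from Lemma \ref{lem:A-support}.
\item[(c)] \emph{Its central character is trivial.} We have $\bfU_1(\A)=\bfU_1(\Q)\bfU_1(\R)\bfU_1(\widehat\Z)$, and the scalars $\bfU_1(\widehat\Z)$ lie in $K'(N)$. So $\pi$ has trivial central character. Hence $\det\phi_{\psi_v}$, which is the central character of $\tau_{0,v}$, is trivial for almost all $v$.
\end{enumerate}
The infinitesimal character of $\pi_\infty$ is $(k+\frac32,k+\frac12,-k-\frac12,-k-\frac32)$. If $\chi_\infty(z)=(z/\bar z)^a$, then $a\pm\frac12$ are two of these numbers. So either $a=\pm(k+1)$, or $a=k=0$.

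\medskip
\emph{Case 1: $a=\pm(k+1)$.} Then $\tau_0$ has infinitesimal character $(\frac12,-\frac12)$. By (c) it is self-dual, hence Galois invariant. So it is the base change of a cuspidal representation $\sigma$ of $GL_2(\A)$. The component $\sigma_\infty$ is the discrete series of weight $2$. The central character of $\sigma$ is $1$ or $\omega_E$, and it is even, so it is trivial.

By (a) and (b), $\sigma$ is unramified at all $q\geq5$ and has conductor exponent at most one at $2$. By (b), inertia at $3$ acts through $\mathrm{Gal}(E_3/\Q_3)$. It acts with trivial determinant, hence by scalars. After replacing $\sigma$ by $\sigma\otimes\omega_E$ if necessary, the conductor exponent at $3$ is also at most one. This produces a nonzero element of $S_2(\Gamma_0(6))$, which is impossible since $X_0(6)$ has genus zero.

\medskip
\emph{Case 2: $a=k=0$.} We construct an automorphic representation of level one. At every non-split finite place $v$, the character $\chi_v$ is unramified and trivial on $\Q_v^\times$. Hence $\chi_v=1$ at the inert places, and $\chi_3\in\{1,\kappa_E\}$. Also $\chi_\infty=1$.

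Write $\chi=\xi_E$ and $\pi'=\pi\otimes(\xi^{-1}\circ\det)$. We compare the parameter $\psi'$ of $\pi'$ with a second parameter $\psi_0$:
\[
\psi'=(1\boxtimes S_2)\oplus(\tau_0\otimes\chi^{-2}),\qquad \psi_0=(1\boxtimes S_2)\oplus\tau_0 .
\]
They agree, summand by summand, at every non-split place.

They also have the same Arthur character. Indeed, use an additive character of $\A_E/E$ that factors through the trace. A split prime contributes
\[
\varepsilon(\tfrac12,\rho_w)\,\varepsilon(\tfrac12,\rho_w^\vee)=\omega_{\rho_w}(-1)
\]
to the root number of a conjugate self-dual representation $\rho$ with central character $\omega_\rho$. By (c), this equals $1$ both for $\rho=\tau_0$ and for $\rho=\tau_0\otimes\chi^{-2}$. The other local factors coincide, so $\varepsilon(\frac12,\tau_0)=\varepsilon(\frac12,\tau_0\otimes\chi^{-2})$.

Define $\pi_{0,v}=\pi'_v$ at the non-split places. At the split places let $\pi_{0,v}$ be the unique member of $\Pi_{\psi_{0,v}}$, which is unramified by (a). The split places do not contribute to the condition in Theorem \ref{thm:A-AMF}(1). Since $\pi'$ is automorphic, so is $\pi_0=\bigotimes\pi_{0,v}$, with parameter $\psi_0$.

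Now $\pi_0$ contains a nonzero function $f$ which is invariant under $G_\infty\prod_{v\ne3}K_v$, and on which $K_3$ acts by $1$ or by $\kappa\circ\det$. By Proposition \ref{prop:U-class}, $f(1)\neq0$. The element $\diag(1,1,1,-1)\in C$ then rules out $\kappa\circ\det$, and so $f$ is constant. But the trivial representation has parameter $1\boxtimes S_4\ne\psi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:R-tempered}]
If $\psi$ is generic, then $\pi$ is tempered by \eqref{eq:temp} and Theorem \ref{thm:A-AMF}(4). If $\psi=\chi\boxtimes S_4$, then $\pi$ is one-dimensional at the split places, hence one-dimensional by strong approximation.

A conjugate-symplectic character restricts to $\omega_E$, so it is ramified at $3$. By Lemma \ref{lem:A-support} it cannot occur in $\psi$. This excludes $(\chi\boxtimes S_3)\oplus\chi'$ and $(\chi\boxtimes S_2)\oplus\chi'\oplus\chi''$. The remaining shapes are excluded by Propositions \ref{prop:R-Speh} and \ref{prop:R-endo}.
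\end{proof}

\section{Hecke operators}\label{sec:H}

In this section we translate Theorem \ref{thm:R-tempered} into statements about lattices and Hecke operators.

Identify $G_\infty$ with $U(4)$. It acts by $A\mapsto gAg^t$ on the space $Y_\infty$ of alternating unitary matrices modulo scalars. We have
\[
Y_\infty=U(4)/U(1)Sp(2)\cong\R\mathbb P^5.
\]
The space $L^2(Y_\infty)$ is the sum of the spherical harmonics of degrees $2k$, which have highest weights $(k,k,-k,-k)$.

Let $p\equiv1\pmod3$. By Proposition \ref{prop:U-class}, the cosets in $K_p\diag(p,1,1,1)K_p/K_p$ have a set of representatives $\Sigma_p\subset\bfG(\Z[1/p])$. For $f\in L^2(Y_\infty)$ define
\[
(T_pf)(y)=\sum_{s\in\Sigma_p}\frac1{|C|}\sum_{c\in C}f(cs^{-1}y).
\]

\begin{proof}[Proof of Theorem \ref{thm:I-main}]
By strong approximation, the reduction of $\bfG(\Z[1/p])$ modulo $N$ contains $SL_4(\Z/N)$. So the index of $\Lambda_p(N)$ tends to infinity.

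Let $\bar G_p$ be $G_p$ modulo its center, and let $K(N)^p$ be the part of $K(N)$ away from $p$. Then $L^2(\Lambda_p(N)\backslash\bar G_p)$ embeds $G_p$-equivariantly in $L^2(\bfG(\Q)\backslash\bfG(\A)/G_\infty K(N)^p)$. Part (1) is therefore the case $k=0$ of Theorem \ref{thm:R-tempered}.

For $p=2,3$, the same theorem treats all representations with a $K'_p$-fixed vector. For (2) it remains to show that an irreducible representation with an Iwahori-fixed vector and no $K'_p$-fixed vector is tempered. The Iwahori--Hecke algebra is generated by elements $t_0,t_1$ with $(t_i+1)(t_i-q_i)=0$, together with a central involution if $p=3$. Here $t_0$ belongs to $K'_p$, and $(q_0,q_1)$ is $(8,8)$ or $(9,3)$. If there is no $K'_p$-fixed vector, then $t_0$ acts by $-1$, and the module is one-dimensional. The translation $t_0t_1$ acts on it by a scalar of modulus at most $q_1\le\sqrt{q_0q_1}$. By Casselman's criterion the representation is tempered.

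The conclusion of (2) persists if $\bar G_p$ is enlarged to the adjoint group, in which it has index two. Indeed, an irreducible subrepresentation for the larger group restricts to a sum of conjugates of one for $\bar G_p$.

For (3), Proposition \ref{prop:U-class} identifies $L^2(Y_\infty)^C$ with the functions on $\bfG(\Q)\backslash\bfG(\A)$ that are invariant under $U(1)Sp(2)\times K$. There $T_p$ acts as the usual Hecke operator, and it vanishes on the orthogonal complement of $L^2(Y_\infty)^C$. The one-dimensional representations contribute only the constants. On every other representation, $T_p$ acts by $p^{3/2}$ times the sum of four Satake parameters. These have modulus one by Theorem \ref{thm:R-tempered}.
\end{proof}

\begin{example}
Let $p=7$. For a nonzero vector $v$ whose entries are zero or sixth roots of unity, put $m=v^*Hv\in\{1,\dots,5\}$ and
\[
s_v=I+\frac{\zeta_m-1}{m}\,vv^*H,
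\]
where
\[
\zeta_1=\zeta_2=\zeta_4=\tfrac{-1-4\sqrt{-3}}7,\qquad\zeta_3=\tfrac{-13-3\sqrt{-3}}{14},\qquad\zeta_5=\tfrac{-11+5\sqrt{-3}}{14}.
\]
Each $\zeta_m$ is $1$ modulo $m$, and is a unit times $(2+\sqrt{-3})/(2-\sqrt{-3})$. The sixth roots of unity represent $\F_7^\times$, so these $400$ complex reflections form a set $\Sigma_7$. The bound on $T_7$ is $4\cdot7^{3/2}\approx74.08$.

As an illustration, the $C$-invariant harmonics of degree four are spanned by $\sum_{i=1}^3|A_{i4}|^4-\frac12$. A direct computation with the $s_v$ gives the eigenvalue
\[
\frac{736}{49}=7^{3/2}\left(\frac{1016}{7^{7/2}}-\frac{40}{7^{5/2}}\right).
\]
Here $1016$ and $-40$ are the seventh coefficients of the newforms in $S_8(\Gamma_0(2))$ and $S_6(\Gamma_0(3))$. This matches the generic parameter formed by their base changes.
\end{example}

\section{Finiteness}\label{sec:F}

In this section we prove that infinite Ramanujan families do not exist in higher dimension.

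We change notation. Let $E/F$ be a CM extension, $V$ a totally definite Hermitian space of dimension $n$ with a fixed lattice, and $\p$ any prime of $F$. Let $\Delta=\mathbf{SU}(V)(\mO_F[1/\p])$. Let $G$ be any group between the image of $\mathbf{SU}(V)(F_\p)$ and $\mathbf{PU}(V)(F_\p)$. Let $\Lambda\le G$ be a lattice containing the image of $\Delta$, for example the principal $\p$-arithmetic group. For $\Gamma\le\Lambda$, write $\Gamma'$ for its preimage in $\Delta$. We call $\Gamma$ a congruence subgroup if $\Gamma'$ is one.

\begin{thm}\label{thm:F-finite}
If $n\ge5$, then for any compact open $J\le G$, only finitely many congruence subgroups of $\Lambda$ are $J$-Ramanujan.
\end{thm}

Put $r=1$ if $n=5$ and $r=2$ if $n\geq6$, so that $2r<n-1$. For a nondegenerate subspace $W$ of dimension $r$, let $\bfH_W=\mathbf{SU}(W^\perp)$.

\begin{prop}\label{prop:F-orbits}
Let $W\subset V$ have dimension $r$, and let $\Delta_W=\Delta\cap\bfH_W(F)$. There is $c_W>0$ such that every $J$-Ramanujan subgroup $\Gamma$ of finite index in $\Lambda$ satisfies
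\[
[\Delta_W:\Delta_W\cap\Gamma']\ge c_W\,[\Delta:\Gamma'].
\]
\end{prop}

\begin{proof}
Let $H$ be the image of $\bfH_W(F_\p)$ in $G$, and $J_H=J\cap H$. The orbit $\Gamma\backslash\Gamma H$ is compact. Let $\mu$ be its invariant probability measure, and let $m_J$ be the Haar probability measure of $J$. Then $\mu*m_J$ has a $J$-invariant density $\varphi\ge0$ with respect to the invariant probability measure on $\Gamma\backslash G$.

For $h\in H$, let $A_h$ be convolution with the uniform probability measure on $JhJ$. The subset $J_HhJ$ has relative measure
\[
\rho(h)=|J_HhJ_H/J_H|\,/\,|JhJ/J|.
\]
Since $\mu$ is $H$-invariant, its convolution with the uniform measure on $J_HhJ$ is $\mu*m_J$. Therefore $A_h\varphi\ge\rho(h)\varphi$ pointwise.

Let $\varphi_0$ be the projection of $\varphi$ to the one-dimensional representations. The group $G$ has finitely many characters and $\int\varphi=1$, so $\|\varphi_0\|\ll1$. By the Ramanujan property and \cite{CHH},
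\begin{equation}\label{eq:F-bound}
\rho(h)\|\varphi\|\le\|A_h\varphi\|\ll1+\Xi(h)\|\varphi\|,
\end{equation}
where $\Xi$ is the Harish-Chandra function of $G$. The implied constant does not depend on $\Gamma$ or $h$.

Since $\dim W^\perp\geq4$, it contains a hyperbolic plane over $F_\p$. Let $h_k$ act on this plane by $\diag(\varpi^k,\varpi^{-k})$ and trivially on its complement, where $\varpi$ is a uniformizer of $F_\p$. If $q$ is the size of the residue field, then
\[
|Jh_kJ/J|\asymp q^{2k(n-1)},\qquad |J_Hh_kJ_H/J_H|\asymp q^{2k(n-r-1)},\qquad\Xi(h_k)\ll k^{O(1)}q^{-k(n-1)}.
\]
As $2r<n-1$, we have $\Xi(h_k)/\rho(h_k)\to0$. Taking one sufficiently large $k$ in \eqref{eq:F-bound} gives $\|\varphi\|\ll1$. By Cauchy--Schwarz, the support of $\varphi$ has measure $\gg1$.

On the other hand, $H=\Delta_W\Omega$ for a compact set $\Omega$. So the support of $\varphi$ is covered by $[\Delta_W:\Delta_W\cap\Gamma']$ translates of $\Omega J$. Each has measure $\ll[\Lambda:\Gamma]^{-1}\le[\Delta:\Gamma']^{-1}$.
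\end{proof}

The next lemma is the step that fails for $n=4$, because of $Sp_4$. Its proof for $n\ge6$ is Larsen's alternative \cite{Kat}.

\begin{lem}\label{lem:F-algebraic}
Let $k$ be a field of characteristic zero and $\bfS=\prod_j\mathrm{Res}_{k_j/k}\mathbf{SU}(V_j)$. Here $k_j/k$ is finite, and $V_j$ is a nondegenerate Hermitian module of rank $n\ge5$ over a quadratic \'etale $k_j$-algebra. Let $\bfM\le\bfS$ be a connected $k$-subgroup such that
\begin{equation}\label{eq:F-open}
\Lie\bfM+\Lie\bfH_W=\Lie\bfS
\end{equation}
for every family $W=(W_j)$ of nondegenerate submodules of rank $r$. Then $\bfM=\bfS$.
\end{lem}

\begin{proof}
Choose a basis of each $W_j$. Then $\bfS/\bfH_W$ is the variety of $r$-frames with the same Gram matrices, and \eqref{eq:F-open} says that the $\bfM$-orbit of the chosen frame is dense in it.

Suppose that $\bfM$ is not reductive. By the Borel--Tits theorem it lies in a proper $k$-parabolic subgroup. In some factor it therefore preserves a nonzero totally isotropic subspace $U$, or, if the algebra is split, a proper nonzero subspace $U\subset k_j^n$. If the algebra is split or $\dim U<n/2$, there is a non-isotropic vector orthogonal to $U$, and we take it as the first vector of the frame. Otherwise $\dim U=n/2$ and $r=2$, and we take $W_j$ to be a hyperbolic plane that meets $U$. In both cases the frame lies in a proper closed $\bfM$-invariant subset, a contradiction.

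So $\bfM$ is reductive. Over $\bar k$ we have $\bfS=SL_n^d$, and $\bfM$ fixes no nonconstant function on $(SL_n/SL_{n-r})^d$. Hence it fixes no vector in a nontrivial irreducible representation that has an $SL_{n-r}^d$-fixed vector. By the branching rule, an irreducible representation of $SL_n$ has an $SL_{n-r}$-fixed vector if its highest weight has at most $r$ positive and at most $r$ negative entries. This includes $\mathfrak{sl}_n$ and $\mathrm{Sym}^2$. If $r=2$, it also includes every constituent of $\mathrm{End}(\mathfrak{sl}_n)$.

Consider the projection of $\bfM$ to one factor. It has no invariants in $\mathfrak{sl}_n$, so it is irreducible on $\bar k^n$. If $r=2$, it is also irreducible on $\mathfrak{sl}_n$, so its Lie algebra is $\mathfrak{sl}_n$. If $n=5$, the proper connected irreducible subgroups of $SL_5$ are $SO_5$ and $PGL_2$, and both have an invariant in $\mathrm{Sym}^2$. Thus all the projections are onto.

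If $\bfM\neq\bfS$, then by Goursat's lemma two of the factors $\mathfrak{sl}_n$ are isomorphic $\bfM$-modules. This gives an invariant in their exterior tensor product, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:F-finite}]
The group $\Lambda$ is finitely generated and contains the image of $\Delta$ with finite index. So it suffices to bound $[\Delta:\Gamma']$.

By strong approximation, the congruence completion of $\Delta$ is a product $\widehat\Delta=\prod_\ell\Delta_\ell$ over the rational primes. Here $\Delta_\ell$ is compact and open in $\prod_{v\mid\ell,\,v\ne\p}\mathbf{SU}(V)(F_v)$. Let $\mathcal M$ be the set of closures $M\le\widehat\Delta$ of the groups $\Gamma'$, as $\Gamma$ runs over the $J$-Ramanujan congruence subgroups. Then $[\Delta:\Gamma']=[\widehat\Delta:M]$.

Let $\widehat H_W$ be the pointwise stabilizer of $W$ in $\widehat\Delta$. Applying Proposition \ref{prop:F-orbits} to all $\Delta$-conjugates of $\Gamma$ gives
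\begin{equation}\label{eq:F-volume}
\vol(Mg\widehat H_W)\ge c_W\qquad\text{for all }M\in\mathcal M,\ g\in\widehat\Delta,
\end{equation}
for the Haar probability measure. The same inequality holds in every quotient of $\widehat\Delta$.

\medskip
\emph{Step 1: for each $\ell$, the projections $M_\ell$ have bounded index in $\Delta_\ell$.} Otherwise, take a sequence of them whose indices tend to infinity. After passing to a subsequence, their images in each finite quotient of $\Delta_\ell$ stabilize. The limit is a closed subgroup $M_\infty$, hence an $\ell$-adic Lie group, and it still satisfies \eqref{eq:F-volume}.

The map $(m,h)\mapsto mgh$ has constant rank and an image of positive measure. Hence $\Lie M_\infty+\Lie\bfH_{gW}=\Lie\Delta_\ell$. The $\Delta_\ell$-orbits on nondegenerate local subspaces are open, so by weak approximation every such subspace has the form $gW$ with $W$ rational. By Lemma \ref{lem:F-algebraic} with $k=\Q_\ell$, the group $M_\infty$ is Zariski dense. Then $\Lie M_\infty$ is an ideal, and the equality of Lie algebras shows that it contains every simple factor. So $M_\infty$ is open.

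Choose an open normal pro-$\ell$ subgroup $P$ of $\Delta_\ell$ inside $M_\infty$. Its Frattini subgroup is open, and the members of our sequence eventually agree with $M_\infty$ modulo this subgroup. They then contain $P$, a contradiction.

\medskip
\emph{Step 2: there is $\ell_0$ such that $M_\ell=\Delta_\ell$ for all $M\in\mathcal M$ and $\ell>\ell_0$.} Let $\bfS=\mathrm{Res}_{F/\Q}\mathbf{SU}(V)$. We use two standard facts, valid for large $\ell$ (\cite{MVW,Nor}, see also \cite[\S2]{Bre}). First, a closed subgroup of $\Delta_\ell=\bfS(\Z_\ell)$ that maps onto $\bfS(\F_\ell)$ equals $\Delta_\ell$. Second, a proper subgroup of $\bfS(\F_\ell)$ lies in a proper algebraic subgroup whose complexity is bounded independently of $\ell$.

If the claim fails, then for infinitely many $\ell$ some $M\in\mathcal M$ has a proper image in $\bfS(\F_\ell)$. Let $k$ be a nonprincipal ultraproduct of these fields $\F_\ell$. Let $\bfM$ be the Zariski closure of the ultraproduct of these images. By the second fact, $\bfM$ is a proper $k$-subgroup of $\bfS$.

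All nondegenerate submodules of rank $r$ modulo $\ell$ are conjugate under $\bfS(\F_\ell)$. So \eqref{eq:F-volume}, for one fixed rational subspace, shows the following: for every $W$ over $k$, the set $\bfM(k)\bfH_W(k)$ contains an ultraproduct of subsets of $\bfS(\F_\ell)$ whose densities are bounded below. A hypersurface of bounded degree has density $O(1/\ell)$, so $\bfM\bfH_W$ is Zariski dense. As $k$ has characteristic zero, \eqref{eq:F-open} holds for the identity component of $\bfM$. This contradicts Lemma \ref{lem:F-algebraic}.

\medskip
\emph{Step 3: conclusion.} Each $\Delta_\ell$ lies in $GL_D(\Z_\ell)$, where $D=n[E:\Q]$. Enlarge $\ell_0$ so that $\ell_0>D$, and let $\ell>\ell_0$. By Step 2 and Goursat's lemma, $\Delta_\ell/(M\cap\Delta_\ell)$ is a quotient of a closed subgroup of $\prod_{\ell'\ne\ell}\Delta_{\ell'}$. Since $\ell>D$, its Sylow $\ell$-subgroups are abelian. By the first fact in Step 2, every simple quotient of $\Delta_\ell$ is a group $PSL_n$ or $PSU_n$ over a field of characteristic $\ell$, whose Sylow $\ell$-subgroups are not abelian. Hence $\Delta_\ell\subset M$.

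We may therefore regard $M$ as a subgroup of $\prod_{\ell\le\ell_0}\Delta_\ell$. Fix open pro-$\ell$ subgroups $P_\ell\le\Delta_\ell$. The group $M\cap\prod P_\ell$ has bounded index in $M$, so by Step 1 its projections have bounded index in the groups $P_\ell$. Being pronilpotent, it is the product of these projections. Thus $[\widehat\Delta:M]$ is bounded.
\end{proof}

\begin{thebibliography}{EFMP}
\small
\bibitem[AGI+]{AGI} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.
\bibitem[Bre]{Bre} E. Breuillard, \emph{Approximate subgroups and super-strong approximation}, Groups St Andrews 2013, Cambridge Univ. Press, 2015.
\bibitem[BS]{BS} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).
\bibitem[BZ]{BZ} J. Bernstein and A. Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
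\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[Clo]{Clo} L. Clozel, \emph{Automorphic forms and the distribution of points on odd-dimensional spheres}, Israel J. Math. 132 (2002).
\bibitem[CZ]{CZ} R. Chen and J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, J. Eur. Math. Soc. 27 (2025), 4769--4843.
\bibitem[DEP]{DEP} R. Dalal, S. Evra and O. Parzanchevski, \emph{Optimal expansion in unitary groups I: Golden adelic groups and cutoff}, arXiv preprint, 2025.
\bibitem[DMZ]{DMZ} R. Dalal, A. M\'inguez and J. Zou, \emph{Ramanujan complexes from unitary groups over number fields}, arXiv:2603.06156.
\bibitem[EFMP]{EFMP} S. Evra, B. Feigon, K. Maurischat and O. Parzanchevski, \emph{Ramanujan bigraphs}, arXiv:2312.06507.
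\bibitem[EP]{EP} S. Evra and O. Parzanchevski, \emph{Ramanujan complexes and Golden Gates in $PU(3)$}, Geom. Funct. Anal. 32 (2022), 193--235.
\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[How]{How} R. Howe, \emph{Automorphic forms of low rank}, Lecture Notes in Math. 880, Springer, 1981.
\bibitem[Kat]{Kat} N. Katz, \emph{Larsen's alternative, moments, and the monodromy of Lefschetz pencils}, Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[Li]{Li} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).
\bibitem[LLP]{LLP} E. Lubetzky, A. Lubotzky and O. Parzanchevski, \emph{Random walks on Ramanujan complexes and digraphs}, J. Eur. Math. Soc. 22 (2020).
\bibitem[LPS86]{LPS86} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Hecke operators and distributing points on the sphere I}, Comm. Pure Appl. Math. 39 (1986).
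\bibitem[LPS88]{LPS88} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988).
\bibitem[LR]{LR} E. Lapid and S. Rallis, \emph{On the local factors of representations of classical groups}, Automorphic representations, $L$-functions and applications, de Gruyter, 2005.
\bibitem[LSV]{LSV} A. Lubotzky, B. Samuels and U. Vishne, \emph{Ramanujan complexes of type $\tilde A_d$}, Israel J. Math. 149 (2005).
\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[MVW]{MVW} C. Matthews, L. Vaserstein and B. Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. 48 (1984).
\bibitem[Nor]{Nor} M. Nori, \emph{On subgroups of $GL_n(\F_p)$}, Invent. Math. 88 (1987).
\bibitem[Ta\"i]{Tai} O. Ta\"ibi, \emph{Dimensions of spaces of level one automorphic forms for split classical groups using the trace formula}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
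\end{thebibliography}

\end{document}
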